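\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb E}
\title[Covering vertex-transitive graphs by cycles]{Covering vertex-transitive graphs by a bounded number of cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Lov\'asz asked in 1969 whether the vertices of every connected vertex-transitive graph lie on one path. Li and Methuku recently showed that such a graph on \(n\) vertices has a cycle of length \(n^{1-o(1)}\), and Ma and Zhao obtained a cycle of length \(\Omega(n)\).

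We strengthen both results by proving that, for an absolute constant \(K\), \emph{all} vertices of such a graph can be covered by \(K\) cycles whenever \(n\ge3\). If the degree is \(d\), all edges can be covered by \(Kd\) cycles, which is optimal up to the constant. Moreover, a single cycle passes within distance \(K\) of every vertex. The main tool is a sparse network, embedded at random from the largest scale down to the smallest, that closes a family of paths attached to it into one cycle.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A graph is \emph{vertex-transitive} if its automorphism group acts transitively on its vertices. All graphs in this paper are finite and undirected, and they are simple unless we call them multigraphs. The Lov\'asz conjecture~\cite{Lovasz} asserts that every connected vertex-transitive graph has a Hamiltonian path. Thomassen conjectured that all but finitely many have a Hamiltonian cycle; see~\cite{Babai}. Hamiltonicity is known for large graphs of linear degree~\cite{CHM}, and for large Cayley graphs of order \(n\) and degree at least \(n^{1-\delta}\), where \(\delta>0\) is a small constant~\cite{BDMP}.

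For general connected vertex-transitive graphs, progress has been measured by the length of a longest cycle. Babai's bound \(\Omega(\sqrt n)\)~\cite{Babai} was improved by DeVos~\cite{DeVos}, by Groenland, Longbrake, Steiner, Turcotte and Yepremyan~\cite{GLSTY}, by Norin, Steiner, Thomass\'e and Wollan~\cite{NSTW}, and by Buci\'c, Christoph, Pokrovskiy and Steiner~\cite{BCPS}, who reached \(n^{2/3-o(1)}\). Li and Methuku~\cite{LM}, and independently Buci\'c et al.~\cite{BCPS2}, then proved the bound \(n^{1-o(1)}\). The strongest general result is the following.

\begin{theorem}[Ma and Zhao~\cite{MZ}]\label{thm:MZ}
There is \(c>0\) such that every connected vertex-transitive graph on \(n\ge3\) vertices has a cycle of length at least \(cn\). If its degree \(d\) is sufficiently large, it has a cycle of length at least \((1-d^{-1/100})n\).
\end{theorem}

These results keep a single cycle and allow it to miss vertices. One can instead insist on covering every vertex and ask how many cycles are needed. Applying random automorphisms to the cycle in Theorem~\ref{thm:MZ} shows that \(O(\log n)\) cycles suffice. To obtain a bounded number in this way, one would need a cycle missing only \(n^{1-\Omega(1)}\) vertices; even length \((1-o(1))n\) would not be enough. We prove that a bounded number of cycles always suffices, and that they can be made to contain any prescribed matching.

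\begin{theorem}\label{thm:main}
There is an absolute constant \(K\) such that every connected vertex-transitive graph \(X\) on at least three vertices has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The vertices of \(X\) can be covered by at most \(K\) cycles.
\item The edges of any subgraph of maximum degree \(\Delta\) can be covered by at most \(K\Delta\) cycles of \(X\).
\item Any set of edges at pairwise distance at least \(K\) can be covered by at most two cycles.
\item Some cycle passes within distance \(K\) of every vertex.
\end{enumerate}
\end{theorem}

Part (i) gives a cycle of length at least \(n/K\), so it contains the main theorem of~\cite{LM} and the linear bound of~\cite{MZ}. Neither result is used in our proof. If \(X\) has degree \(d\), part (ii) covers all its edges by \(Kd\) cycles, and at least \(d/2\) cycles are always necessary. Thomassen's conjecture says that one cycle suffices in (i) for large \(n\). We do not prove this, or the Lov\'asz conjecture: our constant is very large, and our cycles may intersect.

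Several ingredients come from earlier work. From Li and Methuku~\cite{LM} we take the use of random shortest paths along a traversal of a spanning tree, with intersections controlled by vertex-transitivity and the Lov\'asz local lemma. Like Ma and Zhao~\cite{MZ}, we distinguish cases by the growth of balls and use the structure theorem of DeVos and Mohar~\cite{DM} when growth is slow. Merging cycles through pairs of connecting paths also appears in~\cite{MZ}, where it is adapted from an argument of Segal and Verstra\"ete. Reserving a flexible structure before knowing what it must join is the principle of the absorption method~\cite{RRS} and of the linking structures in~\cite{DMMPS}. Our main contribution is such a structure that is accessible from almost everywhere at a bounded scale, together with its embedding in vertex-transitive graphs of fast growth.

\subsection{Structure of the paper}
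We outline the argument in Section~\ref{sec:overview} and gather tools in Section~\ref{sec:prelim}. Section~\ref{sec:network} describes the network as an abstract graph. Sections~\ref{sec:routes}--\ref{sec:hooks} embed it in graphs of fast growth and use it to find the cycles. Section~\ref{sec:slow} treats slow growth, and Section~\ref{sec:assembly} deduces Theorem~\ref{thm:main}.

\section{Proof overview}\label{sec:overview}

The main task is to cover a given matching \(M\) by boundedly many cycles. We follow the growth of balls until it first drops below a fixed polynomial of very high degree. Near that scale there is a radius \(R\) at which multiplying the radius by ten multiplies the volume by at most a constant. The two cases depend on whether balls of radius \(R\) are large or have bounded size.

\subsection{Fast growth: a reserved network}
The network has a hierarchy of levels. Suppose that disjoint paths have their ends at one level. The next level joins some of these ends in pairs, without closing a cycle, and passes the remaining ends upwards. At the top, a strip of width two running through the whole graph closes all remaining paths into one cycle.

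We embed the strip first, at scale \(R\), and then add the lower levels in order. Lower levels are denser, but their edges are represented by random shortest paths chosen at smaller scales, so they can avoid what is already present. We maintain two conditions. The embedded part is rarely met by a random path of any smaller scale, wherever the random choice begins. Also, most vertices have many unobstructed paths to the lowest level built so far.

A network may obstruct the edges of \(M\) that lie next to it. We therefore embed two networks, far enough apart that no edge of \(M\) is obstructed by both. Each edge of \(M\) extends to a path of bounded length with both ends on one network. These paths split into boundedly many compatible families, and each family lies on one cycle.

\subsection{Slow growth: merging local cycles}
Here the degree is bounded, so it is enough to find a cycle through a set of edges that are far apart. By the theorem of DeVos and Mohar, either the graph resembles a long cycle, or it is highly connected locally. In the first case we construct the cycle directly. In the second, we put each edge on a local cycle and merge these cycles in boundedly many rounds.

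\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Graph notation}
Throughout, \(X\) is a connected vertex-transitive graph on \(n\ge3\) vertices. It is 2-connected and has a matching that misses at most one vertex~\cite[Sections~3.4 and~3.5]{GR}. \emph{Disjoint} means vertex-disjoint. A \emph{geodesic} is a shortest path between its ends, possibly a single vertex. For a vertex set \(U\), let \(\partial U\) be the set of vertices outside \(U\) with a neighbour in \(U\). Diameters of sets are measured in \(X\). We write \([k]=\{1,\ldots,k\}\).

The ball \(B(x,r)\) of radius \(r\) about \(x\) has size \(b(r)\), independently of \(x\). Let \(r(N)\) be the least \(r\) with \(b(r)\ge N\), and put \(r(N)=\infty\) for \(N>n\). Fix
\[
 \alpha=10^{-5},\qquad A=10^{10/\alpha}.
\]
Constants in \(O(\cdot)\) depend only on these two numbers. A positive integer \(R\) is a \emph{doubling radius} if \(b(10R)\le A\,b(R)\).

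\begin{definition}
The graph \(X\) is \emph{\(K\)-good} if every matching can be covered by at most \(K\) cycles and statements (iii) and (iv) of Theorem~\ref{thm:main} hold for \(K\).
\end{definition}

Since every edge lies on a cycle, \(X\) is \(K\)-good whenever \(K\ge n\).

\subsection{Geodesics and nets}
The following averaging argument is used in~\cite{BS,LM}.

\begin{lemma}\label{lem:traffic}
Let \(\gamma_{xy}\) be a uniformly random geodesic from \(x\) to \(y\). For every vertex \(z\) and every \(r\ge0\),
\[
 \sum_{(x,y):\,\dist(x,y)\le r}\Pr(z\in\gamma_{xy})\le(r+1)\,b(r).
\]
\end{lemma}
\begin{proof}
By transitivity, the left side does not depend on \(z\). Its sum over all \(z\) is at most \((r+1)nb(r)\).
\end{proof}

\begin{lemma}\label{lem:net}
Let \(R\) be a doubling radius, and let \(Y\) be a maximal set of vertices at pairwise distance greater than \(2R\). Every ball of radius \(9R\) contains at most \(A\) points of \(Y\). Joining points of \(Y\) at distance at most \(5R\) gives a connected graph. For \(t\ge1\), every ball of radius \(tR\) contains at most \(A^{O(t)}\) points of \(Y\), and \(b(tR)\le A^{O(t)}b(R)\).
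\end{lemma}
\begin{proof}
The balls \(B(y,R)\), \(y\in Y\), are disjoint, which gives the first assertion. Along a geodesic, take vertices spaced at most \(R\) apart, and for each a nearest point of \(Y\), which is within distance \(2R\). Consecutive chosen points are within distance \(5R\). This proves connectivity and the bound \(A^{O(t)}\). The last assertion follows because the balls \(B(y,2R)\) cover \(X\).
\end{proof}

\subsection{Probability and rounding}
We use the symmetric Lov\'asz local lemma~\cite{AS}: if each of finitely many events has probability at most \(p\) and is mutually independent of all but at most \(D\) others, where \(ep(D+1)\le1\), then with positive probability none occurs. We also use a standard martingale form of Chernoff's bound.

\begin{lemma}\label{lem:chernoff}
Let \(Y_1,\ldots,Y_m\in[0,B]\) be adapted to a filtration \((\mathcal F_i)\). Put \(S=\sum Y_i\) and \(S^*=\sum\E(Y_i\mid\mathcal F_{i-1})\). For \(\lambda>0\), each of the events \(S\ge2S^*+B\lambda\) and \(S\le S^*/2-B\lambda\) has probability at most \(e^{-\lambda}\).
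\end{lemma}
\begin{proof}
Rescale so that \(B=1\). On \([0,1]\) we have \(e^y\le1+2y\) and \(e^{-y}\le1-y/2\). Hence \(\exp(S-2S^*)\) and \(\exp(S^*/2-S)\) have expectation at most one. Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:destroy}
Let \(G_1,\ldots,G_m\) be independent random objects, each carrying at most \(B\) items, and fix a relation ``the object \(g\) destroys the item \(a\)''. Suppose that every fixed object destroys at most \(B\) of the items of \(G_1,\ldots,G_m\) in expectation. Let \(\nu\) be the expected number of triples \((u,v,a)\) such that \(u\ne v\) and \(G_v\) destroys the item \(a\) of \(G_u\). With probability at least \(1-4e^{-\lambda}\), at most \(4\nu+6B\lambda\) items are destroyed by an object other than their own.
\end{lemma}
\begin{proof}
Let \(Y_u\) count the items of \(G_u\) destroyed by some \(G_v\) with \(v<u\). In the notation of Lemma~\ref{lem:chernoff}, \(S^*\le\sum_v\varphi_v(G_v)\), where \(\varphi_v(g)\) is the expected number of items of \(G_{v+1},\ldots,G_m\) destroyed by \(g\). These summands are independent and lie in \([0,B]\). Their total mean \(\nu_1\) is the contribution to \(\nu\) from \(v<u\). Two applications of Lemma~\ref{lem:chernoff} give \(\sum Y_u\le4\nu_1+3B\lambda\) with probability at least \(1-2e^{-\lambda}\). Repeat with the order reversed and add the bounds.
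\end{proof}

\begin{theorem}[Beck and Fiala~\cite{BF}]\label{thm:BF}
Consider a finite set system in which each element lies in at most \(D\) sets. Any weights in \([0,1]\) on the elements can be rounded to weights in \(\{0,1\}\) so that the total weight of each set changes by at most \(D\).
\end{theorem}

\section{A network that closes paths into a cycle}\label{sec:network}

A \emph{spine} with \(m\) \emph{stations} has four vertices \(a_i,b_i,c_i,s_i\) at each station \(i\in[m]\). Each of \(a_i,b_i\) is adjacent to each of \(a_{i+1},b_{i+1}\), and \(c_i\) is adjacent to \(a_i,b_i,s_i\). The leaves \(s_i\) are its \emph{slots}.

Fix integers \(j_0\le J\) and positive integers \(h_{j_0},\ldots,h_J\). Put \(h_{J+1}=0\), and \(k_j=h_{j+1}+1\) for \(j_0-1\le j\le J\).

\begin{definition}
A \emph{network} consists of a spine and of \emph{units} at levels \(j_0,\ldots,J\). Each slot of the spine is regarded as a unit of level \(J+1\) and class \(1\), whose root is that slot. A unit of level \(j\le J\) has a \emph{class} in \([k_{j-1}]\) and consists of:
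\begin{itemize}
\item a tree with \emph{root} \(o\), in which each vertex has at most two children and all leaves, called \emph{slots}, have depth \(h_j\);
\item a path \(o,o_1,\ldots,o_{k_j}\), which together with the tree forms the \emph{body};
\item for each \(i\in[k_j]\), an edge, called a \emph{leg}, from \(o_i\) to a slot of a unit of level \(j+1\) and class \(i\).
\end{itemize}
The bodies and the spine are disjoint, and no slot receives more than one leg. The \emph{edge of a slot} is the body or spine edge containing it.
\end{definition}

A network has maximum degree at most five.

\begin{lemma}[Closing into one cycle]\label{lem:close}
In a network \(P\), choose one slot from each of a positive even number of units of level \(j_0\). Let \(\Pi\) be any perfect matching of new edges on these slots. Then \(P+\Pi\) has a cycle containing \(\Pi\).
\end{lemma}
\begin{proof}
For \(j=j_0,\ldots,J+1\), we find disjoint nontrivial paths that cover \(\Pi\) and end at roots of level \(j\). They will use no vertex \(o_i\) of level \(j\), no vertex of a higher level, and no spine vertex other than a slot. For \(j=j_0\), extend each edge of \(\Pi\) to the roots of its two units.

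Suppose we have such paths for \(j\le J\). Call their ends \emph{active}, and perform rounds \(i=1,\ldots,k_j\). In round \(i\) we \emph{send} some active ends, which then cease to be active. A sent end is extended along \(o,o_1,\ldots,o_i\) and the \(i\)th leg. Within each unit of level \(j+1\) and class \(i\), move all arriving ends towards the root simultaneously, one edge at a time. When two ends meet, join their paths there. At most one end is left unpaired, and it stops at the root.

The \emph{target} of an active end is the unit reached by its last leg. Initially at most \(2^{k_j-1}\) active ends have any given target. In a round \(i<k_j\), form a multigraph on the targets, with an edge for each path that has two active ends. Orient it so that indegree and outdegree differ by at most one everywhere, and send the end at the tail of each edge. Also send the active end of each path that has only one. No path sends both ends, so no cycle is closed. The number of active ends with a given target falls from \(a\) to at most \(\lceil a/2\rceil\). In round \(k_j\), send all remaining active ends. At most one arrives at each unit, so again no cycle is closed. This completes the induction.

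We now have paths whose ends are slots of the spine. Form a multigraph on \([m]\), with an edge \(ii'\) for each path from \(s_i\) to \(s_{i'}\). Add the path \(1,2,\ldots,m\), and double some edges of this path to make all degrees even. The result is connected and has maximum degree at most four. An Euler tour visits each \(i\) at most twice; use \(a_i\) for the first visit and \(b_i\) for the second. Replacing each edge that represents one of our paths by that path, entered and left through \(c_i\) and \(c_{i'}\), gives the required cycle.
\end{proof}

\section{Random routes in graphs of fast growth}\label{sec:routes}

Sections~\ref{sec:routes}--\ref{sec:hooks} prove the following.

\begin{proposition}[Fast growth]\label{prop:fast}
For every sufficiently large integer \(N_*\) there are \(L\) and \(K\) with the following property. Suppose that \(X\) has a doubling radius \(R\) with \(b(R)\ge L\) and \(R\le b(R)^{\alpha/2}\), and that \(r(N)\le N^{\alpha/2}\) for all integers \(N_*\le N\le b(R)\). Then \(X\) is \(K\)-good.
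\end{proposition}

Fix such a graph and a matching \(M\) in it. Define integers \(N_0<\cdots<N_J\) by
\[
 N_J=b(R),\qquad N_{j-1}=\lceil N_j^{1-\alpha}\rceil,
\]
stopping at the last term that is at least \(N_*\). Put \(\ell_j=N_j^\alpha\) and \(r_j=r(N_j)\). Then \(N_0\le N_*^2\), and
\begin{equation}\label{eq:scales}
 r_j\le\min\{R,\sqrt{\ell_j}\},\qquad N_{j-1}\ge N_j/\ell_j,\qquad N_{j-1}^{1+\alpha/2}\le N_j\le N_{j-1}^2 .
\end{equation}
We assume throughout that \(N_*\) is large enough for our estimates. In particular, constants and powers of \(\log N_j\) are absorbed into powers of \(\ell_j\). In these three sections, \emph{bounded} means bounded in terms of \(N_*\).

\subsection{Sparse systems of routes}
We first select a limited supply of geodesics at each scale. This removes all dependence on the degree of \(X\).

\begin{lemma}\label{lem:routes}
For each \(j\) there is a multiset of oriented geodesics of length at most \(r_j\), invariant under reversal, such that exactly \(N_j\) start at each vertex, at most \(\ell_j\) have given first and last vertices, and at most \(\ell_jN_j\) contain any given vertex.
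\end{lemma}
\begin{proof}
Put \(D=r_j+4\) and \(\kappa=\lfloor N_j/2\rfloor-D\). For each ordered pair at distance at most \(r_j\), divide weight \(\kappa/b(r_j)\le1\) equally among its geodesics. The geodesics starting at a given vertex have total weight \(\kappa\), as do those ending there. By Lemma~\ref{lem:traffic}, those containing a given vertex have total weight at most \(\kappa(r_j+1)\).

Apply Theorem~\ref{thm:BF} to these three kinds of sets and to the sets of geodesics with given first and last vertices. Each geodesic lies in at most \(D\) sets. Take the selected geodesics together with their reversals. Between \(N_j-4D-1\) and \(N_j\) start at each vertex. Add one-vertex paths to make this number \(N_j\). The two upper bounds follow from \(r_j\le\sqrt{\ell_j}\).
\end{proof}

Fix these multisets and call their members \emph{\(j\)-routes}. A \emph{random \(j\)-route from \(x\)} is uniform among those starting at \(x\). Denoting it by \(Q_x\), we have, for all vertices \(x,z\),
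\begin{equation}\label{eq:routes}
 \Pr(Q_x\text{ ends at }z)\le\ell_j/N_j,\qquad \sum_y\Pr(z\in Q_y)\le\ell_j.
\end{equation}

For \(e=uv\in M\), let \(E_e=\{u,v\}\) if \(r_0=1\), and let \(E_e=B(u,2\ell_0+1)\) otherwise. In the second case the degree of \(X\) is less than \(N_0\). Let \(U_e\) be the union of the \(0\)-routes starting in \(E_e\). The sets \(U_e\) have bounded size and diameter, and each vertex lies in boundedly many of them. Fix \(t_0\ge4\), depending only on \(N_*\), such that each \(U_e\) has diameter at most \(\sqrt{\log t_0}\), and the sets \(U_e\) containing any given vertex cover at most \(t_0/2\) vertices.

\subsection{Tests and nearness}
A \emph{test of level \(i\)} is specified by a vertex \(x\) and an index \(i'\in\{i-1,i\}\) with \(i'\ge0\). Take a random \(i'\)-route from \(x\), and then a random \(i\)-route from its last vertex. The second route is the \emph{probe} of the test. By~\eqref{eq:scales} and~\eqref{eq:routes},
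\begin{equation}\label{eq:probe}
 \Pr(z\text{ lies on the probe})\le\ell_i^3/N_i\qquad(z\in V(X)).
\end{equation}

\begin{definition}
For \(t\ge1\), two vertices are \emph{\(t\)-near} if they are equal, or both lie in the range of a test of some level \(i\) with \(N_i^{10}\le t\), or \(t\ge t_0\) and both lie in some \(U_e\). The \emph{range} of a test of level \(i\) is the set of vertices that are \(\ell_i\)-near a vertex of a possible probe. Two sets are \(t\)-near if some vertex of one is \(t\)-near some vertex of the other.
\end{definition}

This is a valid recursion, since \(\ell_i\)-nearness involves only ranges of levels below \(i\). The relation is symmetric and grows with \(t\). Its purpose is to prevent paths of many different large scales from accumulating in the range of one test.

\begin{lemma}\label{lem:near}
Each vertex is \(t\)-near at most \(t\) vertices. If \(t\le N_j\), then \(t\)-near vertices are at distance at most \(r_j\sqrt{\log t}\). The range of a test of level \(i\) has at most \(\ell_i^2N_i^2\) vertices and diameter at most \(r_i\sqrt{\log N_i}\). Each vertex lies in the ranges of at most \(2\ell_i^2N_i^2\) tests of level \(i\).
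\end{lemma}
\begin{proof}
We follow the recursion. Suppose that the first two assertions hold for \(t=\ell_i\). A test of level \(i\) has at most \(N_i^2\) possible probes, each with at most \(\ell_i\) vertices, which bounds the size of its range. The diameter of the range is at most
\[
 4r_i+2r_i\sqrt{\alpha\log N_i}\le r_i\sqrt{\log N_i}.
\]
A given vertex is \(\ell_i\)-near at most \(\ell_i^2N_i\) of the \(i\)-routes, and each of these is a possible probe for at most \(2N_i\) tests. This proves the assertions about level \(i\).

It follows that a vertex shares a range of level \(i\) with at most \(N_i^5\) vertices. The sum of \(N_i^5\) over the levels with \(N_i^{10}\le t\) is at most \(t/4\). Together with the diameter bound and the choice of \(t_0\), this gives the first two assertions for \(t\).
\end{proof}

For a test of level \(i\), let \(f(z)\) be the probability that \(z\) is \(\ell_i\)-near the probe. The \emph{load} of a set \(Z\) on the test is \(\sum_{z\in Z}f(z)\). It is an upper bound for the probability that the probe is \(\ell_i\)-near \(Z\). By~\eqref{eq:probe} and Lemma~\ref{lem:near},
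\begin{equation}\label{eq:f}
 f(z)\le\ell_i^4/N_i,\qquad\sum_zf(z)\le\ell_i^2.
\end{equation}

A \emph{drawing} of a graph assigns to each vertex a \emph{position} in \(X\), and to each edge a geodesic between the positions of its ends, called its \emph{trace}. Nearness and load for drawn edges and subgraphs refer to their traces. Two drawn edges are \emph{nonincident} if they have no common end in the abstract graph. A drawing is \emph{\(t\)-separated} if no two nonincident edges are \(t\)-near.

\begin{lemma}\label{lem:load}
Consider a \(t\)-separated drawing of a graph of maximum degree at most five, and a test of level \(i\). If \(N_i^{10}\le t\), or if at most \(t^{1/20}\) traces meet the range, then the drawing has load at most \(N_i^{-2/5}\).
\end{lemma}
\begin{proof}
A geodesic has at most \(r_i\sqrt{\log N_i}+1\le\ell_i\) vertices in the range, so its load is at most \(\ell_i^5/N_i\le N_i^{-9/10}\). If \(N_i^{10}\le t\), any two edges meeting the range have a common end, so there are at most five of them. Otherwise there are at most \(t^{1/20}\le N_i^{1/2}\).
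\end{proof}

\section{Drawing two networks}\label{sec:drawing}

Let \(j_0\ge2\) be least with \(\ell_{j_0-1}\ge t_0\). By~\eqref{eq:scales}, if \(L\) is large enough then \(j_0\le J\) exists and \(N_{j_0}\) is bounded. Put \(h_j=\lceil30\log_2\ell_j\rceil\) for \(j_0\le j\le J\), so that \(h_j\) and \(k_j\) are \(O(\log N_j)\).

We draw the disjoint union of two networks, of \emph{colours} \(1\) and \(2\), starting with the spines and adding levels \(J,J-1,\ldots,j_0\). The \emph{type} of a unit, and of its slots, is the pair consisting of its colour and class.

\begin{definition}\label{def:access}
Suppose that the spines and the levels above \(j\) have been drawn. A geodesic is \emph{admissible} for the type \(\tau\in[2]\times[k_j]\) if it ends at the position of a slot of level \(j+1\) and type \(\tau\), and is not \(\ell_j\)-near any drawn edge except the edge of that slot.

The drawing is \emph{\(j\)-accessible} if one can declare some vertices \emph{clear}, and give for each clear \(x\) and each \(\tau\) a random admissible geodesic \(\Gamma(x,\tau)\) from \(x\), so that:
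\begin{enumerate}[label=(A\arabic*)]
\item a random \(j\)-route from any vertex ends at a clear vertex with probability at least \(1-\ell_j^{-10}\);
\item \(\sum_{x\text{ clear}}\Pr(z\in\Gamma(x,\tau))\le N_j\ell_j^{-825}\) for all \(z\) and \(\tau\);
\item \(\Gamma(x,\tau)\) is a \(j\)-route if \(j<J\), and has length at most \(3R\) if \(j=J\).
\end{enumerate}
\end{definition}

\subsection{The spines}

\begin{lemma}\label{lem:spine}
There is a \(\sqrt{N_J}\)-separated, \(J\)-accessible drawing of two spines with load at most \(N_i^{-2/5}\) on every test of every level \(i\).
\end{lemma}
\begin{proof}
Write \(N=N_J\), \(\ell=\ell_J\) and \(m=\lceil\ell^{826}\rceil\). Take \(Y\) as in Lemma~\ref{lem:net}. Any ball of radius \(O(R\sqrt{\log N})\) contains at most \(\sqrt\ell\) points of \(Y\).

\emph{The random drawing.}
Walk around a spanning tree of the graph on \(Y\), visiting each point at least once and at most \(A+1\) times. In each spine, assign \(m\) consecutive stations to each visit. Place each vertex of a station assigned to \(y\) uniformly in \(B(y,R)\), independently. Given the positions, choose the traces independently and uniformly. Equivalently, preselect for each edge a random geodesic between every possible pair of positions.

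There are \(O(m)\) edges with an end assigned to \(y\); call them the edges at \(y\). Their traces have length at most \(7R\) and lie in \(B(y,8R)\). Nonincident edges have independent traces. By Lemma~\ref{lem:traffic}, a trace contains a given vertex with probability at most \((10R+1)AN/N^2\le\ell/N\).

Partition \(V(X)\) into sets \(V_y\subseteq B(y,2R)\), for \(y\in Y\). For each \(y\) and colour \(c\), fix \(m\) slots of colour \(c\) assigned to \(y\). For \(x\in V_y\), let \(\Gamma'(x,c)\) be a uniformly random geodesic from \(x\) to a uniformly chosen one of these slots. Given the drawing, call \(x\) clear if, for both colours, \(\Gamma'(x,c)\) is admissible with probability at least \(1/2\). Since \(k_J=1\), types are just colours. Let \(\Gamma(x,c)\) be \(\Gamma'(x,c)\) conditioned on being admissible. Then (A3) holds.

\emph{Bad events.} For each \(y\), consider three events.

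The first is that an edge at \(y\) is \(\sqrt N\)-near a nonincident edge. By Lemma~\ref{lem:near}, at most \(m^2\ell\) pairs are relevant, each with probability at most \(\ell\sqrt N\cdot\ell/N\). So this event has probability at most \(N^{-1/3}\).

The second is that more than \(\sqrt N\) vertices of \(V_y\) are not clear. Fix one of the chosen slots. Its position is independent of all traces except that of its own edge. Averaging over this position, Lemma~\ref{lem:traffic} shows that the random geodesics from all \(x\in V_y\) to the slot contain a given vertex at most \(\ell\) times in expectation. At most \(m\ell\) traces can be \(\ell\)-near these geodesics, and each is \(\ell\)-near at most \(\ell^2\) vertices. The expected number of vertices of \(V_y\) that are not clear is therefore at most \(4m\ell^4\). By Markov's inequality, this event also has probability at most \(N^{-1/3}\).

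The third is that, given the drawing,
\[
 \sum_{x\in V_y}\Pr(z\in\Gamma'(x,c))>\frac{N\ell^{-825}}{2A}
\]
for some \(z\) and \(c\). Only the at most \(AN\) vertices \(z\in B(y,5R)\) are relevant. The left side is a sum of \(m\) independent variables in \([0,AN/m]\), one for each slot, with total mean at most \(\ell\). Lemma~\ref{lem:chernoff} with \(\lambda=\log^3N\) bounds the probability of this event by \(N^{-1/3}\).

The events for \(y\) depend only on choices at points of \(Y\) within distance \(O(R\sqrt{\log N})\). They are thus mutually independent of the events for all but \(\sqrt\ell\) other points. By the local lemma, some drawing avoids all the events.

\emph{Verification.}
This drawing is \(\sqrt N\)-separated. Condition (A2) holds because each vertex is within distance \(5R\) of at most \(A\) points of \(Y\). A ball of radius \(R\) contains at most \(A\sqrt N\) vertices that are not clear, so~\eqref{eq:routes} gives (A1). Finally, every range meets at most \(m\ell\le N^{1/40}\) traces, and Lemma~\ref{lem:load} bounds the loads.
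\end{proof}

\subsection{Adding the levels}

\begin{lemma}\label{lem:levels}
The drawing in Lemma~\ref{lem:spine} can be extended by levels \(j=J,\ldots,j_0\) so that, when level \(j\) is added:
\begin{enumerate}[label=\textup{(\alph*)}]
\item no new edge is \(\ell_j\)-near a nonincident edge, old or new;
\item the new edges have load at most \(3\ell_i^{-22}\) on every test of level \(i<j\) with \(N_i^{10}>\ell_j\);
\item the resulting drawing is \((j-1)\)-accessible.
\end{enumerate}
Moreover, for \(j_0-1\le j\le J\), the spines and the levels above \(j\) together have
\begin{equation}\label{eq:thin}
 \text{load at most }\ell_i^{-21}\text{ on every test of level }i\le j.
\end{equation}
\end{lemma}
\begin{proof}
First note that~\eqref{eq:thin} follows from (a) and (b) for the levels above \(j\). The spines contribute at most \(N_i^{-2/5}\). The levels \(j'\) with \(\ell_{j'}\ge N_i^{10}\) together form an \(N_i^{10}\)-separated drawing, and contribute at most \(N_i^{-2/5}\) by Lemma~\ref{lem:load}. By~\eqref{eq:scales}, there are only \(O(1)\) other levels above \(j\), and (b) applies to each.

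Now suppose that the levels above \(j\) have been drawn, and let \(Z\) be the union of all existing traces. The drawing is \(j\)-accessible and satisfies~\eqref{eq:thin}. Write
\[
 N=N_j,\quad \ell=\ell_j,\quad \ell'=\ell_{j-1},\quad p=\ell^{800}/N,\quad \xi=(\ell')^{-10},\quad \lambda=\log^3N.
\]

\emph{Sampling units.}
Independently for each vertex \(u\), with probability \(p\), start a unit with root at \(u\), a uniformly random type, and the complete binary tree of depth \(h_j\). Draw its body outwards from the root by random \(j\)-routes. If its colour is \(c\) and \(o_i\) is placed at a clear vertex \(x\), draw its \(i\)th leg as an independent copy of \(\Gamma(x,(c,i))\). Discard the unit if some \(o_i\) is not at a clear vertex, or if the unit is not \(\ell^{700}\)-separated. Let \(G_u\) be the resulting drawn unit, possibly empty.

A unit has at most \(\ell^{31}\) edges, each with at most \(\ell\) vertices in its trace. Since the routes are invariant under reversal, the probabilities that a fixed body vertex is placed at \(x\) sum to one over all choices of \(u\), given that the unit is started. Hence~\eqref{eq:routes} and (A2) give
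\begin{equation}\label{eq:density}
 \sum_u\Pr(z\in G_u)\le p\bigl(\ell^{32}+k_jN\ell^{-825}\bigr)\le\ell^{-24}\qquad(z\in V(X)).
\end{equation}

\emph{Loads.}
Fix a test as in (b). Each \(G_u\) has load at most \(N_i^{-2/5}\) by Lemma~\ref{lem:load}. By~\eqref{eq:f} and~\eqref{eq:density}, the sum of their loads has mean at most \(\ell_i^{-22}\). Since \(\log N=O(\log N_i)\), Lemma~\ref{lem:chernoff} shows that
\begin{equation}\label{eq:sampleload}
 \text{the sum of the loads of all the }G_u\text{ is at most }3\ell_i^{-22}
\end{equation}
with probability at least \(1-e^{-\lambda}\).

\emph{Routes to new slots.}
The \emph{thread} of a slot \(s\) consists of the path from \(s\) to the root of its unit, the path \(o,o_1,\ldots,o_{k_j}\), and all legs of the unit. It has \(O(\log N)\) edges.

Fix a type \(\tau\in[2]\times[k_{j-1}]\), and a vertex \(x\) from which a random \((j-1)\)-route is \(\ell'\)-near \(Z\) with probability at most \(\xi\). If \(G_u\) has type \(\tau\), an \emph{item} of \(G_u\) is a pair \((Q,s)\) such that:
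\begin{itemize}
\item \(s\) is a slot of \(G_u\), and \(Q\) is a \((j-1)\)-route from \(x\) to its position;
\item \(Q\) is not \(\ell'\)-near \(Z\) or any edge of \(G_u\) other than the edge of \(s\);
\item no body edge in the thread of \(s\) is \(\ell\)-near \(Z\).
\end{itemize}
Routes are counted with multiplicity. A unit carries at most \(\ell^{32}\) items.

To count items, consider the following experiment. Choose a slot \(s\) of the abstract unit uniformly, and a random \((j-1)\)-route \(Q\) from \(x\). Place \(s\) at the end of \(Q\), draw the body outwards from \(s\) by random \(j\)-routes, and add legs as before. By invariance under reversal, the probability weight of a drawing of the body is the same whether it is generated from the root or from \(s\). Thus, before any unit is discarded, the expected number of pairs \((Q,s)\) of type \(\tau\) satisfying the first condition and any further property is \(\mu\) times the probability of that property in the experiment, where
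\[
 \mu=\frac{N_{j-1}\,p\,2^{h_j}}{2k_{j-1}}\ge\ell^{828}.
\]

Regard the unit, with its legs, as a tree rooted at \(s\). Every edge \(f\) other than the edge of \(s\) has a parent edge in the body. Conditional on anything drawn before that parent edge,~\eqref{eq:routes} and (A2) give
\begin{equation}\label{eq:spread}
 \Pr(z\text{ lies on the trace of }f)\le\frac\ell N\max\{\ell,N\ell^{-825}\}=\ell^{-824}.
\end{equation}
For the edge of \(s\), this bound holds unconditionally by~\eqref{eq:probe}.

Of two nonincident edges, let \(f\) be one at least as far from \(s\) as the other. The other can then be drawn before the parent edge of \(f\). So the unit fails to be \(\ell^{700}\)-separated with probability at most \(\ell^{62}\ell^{701}\ell^{-824}\). Similarly, \(Q\) is \(\ell'\)-near an edge of the unit other than that of \(s\) with probability at most \(\ell^{33}\ell^{-824}\). By (A1), some \(o_i\) is not clear with probability at most \(k_j\ell^{-10}\). The route \(Q\) is \(\ell'\)-near \(Z\) with probability at most \(\xi\). Finally, given the start of the preceding route, each body edge is the probe of a test of level \(j\). By~\eqref{eq:thin}, the third condition fails with probability \(O(\ell^{-21}\log N)\). These probabilities sum to less than \(1/2\), so the expected number of items lies between \(\mu/2\) and \(\mu\).

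\emph{Interference between units.}
Call a drawn unit \emph{light} if it is \(\ell'\)-near at most a proportion \(\xi\) of the \((j-1)\)-routes from \(x\). A unit \emph{destroys} the item \((Q,s)\) if it is \(\ell\)-near the thread of \(s\), or if it is light and \(\ell'\)-near \(Q\). By~\eqref{eq:spread}, any fixed unit destroys in expectation at most
\[
 \mu\bigl(\xi+O(\ell^{33}\ell^{-824}\log N)\bigr)\le B:=2\xi\mu
\]
items. Note that \(B\ge\ell^{32}\). At most \(\ell^3\) vertices are \(\ell\)-near the route or the thread of a given item. By~\eqref{eq:density}, the quantity \(\nu\) in Lemma~\ref{lem:destroy} is therefore at most \(\mu\ell^{-21}\). Say that an item \emph{survives} if no other \(G_v\) destroys it. By Lemmas~\ref{lem:chernoff} and~\ref{lem:destroy}, with probability at least \(1-5e^{-\lambda}\),
\begin{equation}\label{eq:survive}
 \text{at least }\mu/4-4\nu-7B\lambda\ge\mu/5\text{ items survive.}
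\end{equation}

\emph{Choosing the level.}
A unit has depth \(O(\log N)\). By Lemmas~\ref{lem:routes} and~\ref{lem:near} and (A3), at most \(N^{O(\log N)}\) vertices can be \(\ell\)-near \(G_u\) in some outcome. Likewise, each vertex has this property for at most \(N^{O(\log N)}\) choices of \(u\). Thus each instance of~\eqref{eq:sampleload} or~\eqref{eq:survive} shares variables \(G_u\) with at most \(\exp(O(\log^2N))\) other instances. Since \(\lambda=\log^3N\), the local lemma gives an outcome in which all instances hold.

Keep a thread if it is not \(\ell\)-near any other \(G_v\) and none of its body edges is \(\ell\)-near \(Z\). Replace each \(G_u\) by the union of its kept threads. The nonempty results form level \(j\). Two legs ending at the same slot would intersect, so this is a valid level. Conditions (a) and (b) hold by construction.

For (c), declare \(x\) clear if a random \((j-1)\)-route from \(x\) is \(\ell'\)-near \(Z\cup\bigcup_uG_u\) with probability at most \(\xi\), where the \(G_u\) are taken before pruning. By~\eqref{eq:thin} and~\eqref{eq:sampleload}, this union has load at most \((\ell')^{-20}\) on each test of level \(j-1\). Markov's inequality gives (A1).

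If \(x\) is clear, then~\eqref{eq:survive} applies to it and every \(G_u\) is light. For a surviving item \((Q,s)\), the thread of \(s\) is therefore kept and \(Q\) is admissible. In particular, \(Q\) determines \(s\). Let \(\Gamma(x,\tau)\) be the route of a uniformly random surviving item. Then (A3) holds, and
\[
 \sum_{x\text{ clear}}\Pr(z\in\Gamma(x,\tau))\le\frac{5\ell'N_{j-1}}{\mu}\le N_{j-1}(\ell')^{-825},
\]
which is (A2).
\end{proof}

\section{Attaching the matching}\label{sec:hooks}

Fix the drawing from Lemma~\ref{lem:levels}, and let \(Z^c\) be the union of the traces of colour \(c\). The drawing is \(t_0\)-separated, so no set \(U_e\) meets both \(Z^1\) and \(Z^2\). Give \(e\in M\) colour \(1\) if \(U_e\) avoids \(Z^1\), and colour \(2\) otherwise.

Let \(U_e^+\) be the union of all walks that start in \(E_e\) and follow, in order, routes of levels \(0,1,\ldots,j_0-1\) and one further route of level \(j_0-1\). These sets have bounded size and diameter, and each vertex lies in boundedly many of them. A \emph{hook} for an edge \(e\) of colour \(c\) is a path in \(U_e^+\) containing \(e\), whose internal vertices avoid \(Z^c\), and whose ends lie on traces of slot edges in two different units of colour \(c\) and level \(j_0\).

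\begin{lemma}\label{lem:hook}
Every edge of \(M\) has a hook.
\end{lemma}
\begin{proof}
Let \(e=uv\) have colour \(c\). To the graph induced by \(U_e^+\setminus Z^c\), add a new vertex for each unit of colour \(c\) and level \(j_0\). Join it to each vertex that has a neighbour in \(U_e^+\) on the trace of a slot edge of that unit. We need two disjoint paths from \(\{u,v\}\) to the new vertices. By Menger's theorem, it suffices to find one such path avoiding an arbitrary vertex \(w\). Let \(W=\{w\}\) if \(w\in V(X)\), and otherwise let \(W\) be the union of the traces of the unit \(w\). In both cases \(|W|\le\ell_{j_0}^{32}\le\ell_{j_0-1}^{64}\).

There is a path in \(E_e\setminus W\) from an end of \(e\) to a vertex \(x_0\) from which a random \(0\)-route avoids \(W\) with probability at least \(1/2\). If \(w\) is a unit, take \(x_0=u\), since \(U_e\) avoids \(Z^c\). If \(w\in V(X)\) and \(r_0=1\), take an end of \(e\) other than \(w\) and use~\eqref{eq:routes}. In the remaining case,~\eqref{eq:routes} shows that fewer than \(2\ell_0\) vertices are unsuitable. As \(X-w\) is connected, a suitable vertex can be reached from an end of \(e\) in at most \(2\ell_0\) steps.

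From \(x_0\), follow random routes of levels \(0,1,\ldots,j_0-1\). If the last one ends at a clear vertex \(x\), continue along \(\Gamma(x,(c,1))\). The first route lies in \(U_e\), so it avoids \(Z^c\). For \(i\ge1\), the route of level \(i\) is a probe. By~\eqref{eq:thin} and~\eqref{eq:probe}, it meets \(Z^c\cup W\) with probability at most \(\ell_i^{-21}+\ell_i^3/N_i\). By (A1), we fail to reach a clear vertex with probability at most \(\ell_{j_0-1}^{-10}\). By~\eqref{eq:routes} and (A2), the final geodesic meets \(W\) with probability at most \(|W|\ell_{j_0-1}^{-824}\).

These error terms sum to less than \(1/2\). Hence some such walk avoids \(W\) and first meets \(Z^c\) on its final, admissible geodesic. This contact is on a slot edge of level \(j_0\), and gives the required path.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fast}]
Choose a hook for each edge of \(M\). Two hooks \emph{conflict} if they intersect or end on a common unit. Units of level \(j_0\) have traces of bounded total size. Hence each hook conflicts with boundedly many others, and the edges of conflicting hooks are at bounded distance.

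Any nonempty family of pairwise nonconflicting hooks of one colour lies on a cycle. To see this, pair the two slots at the ends of each hook, and apply Lemma~\ref{lem:close}. Deleting the pairs from the resulting cycle leaves disjoint paths in the network, each beginning and ending with a slot edge. The traces of each path form a connected subgraph of \(X\) containing two hook ends. These subgraphs are pairwise disjoint by separation, and they avoid the internal vertices of the hooks. Joining the two hook ends within each subgraph gives a cycle of \(X\) containing all the hooks in the family.

A greedy colouring splits the hooks into boundedly many such families, so boundedly many cycles cover \(M\). If the edges of \(M\) are sufficiently far apart, there are no conflicts, and two cycles suffice.

Finally, take \(M\) to miss at most one vertex, and choose a maximal nonconflicting family of hooks of colour \(1\). For any vertex \(x\), consider a test of level \(j_0-1\) from \(x\). By~\eqref{eq:thin} and~\eqref{eq:probe}, some probe ends at a vertex that is covered by an edge \(e\in M\) and is not \(t_0\)-near \(Z^1\). Then \(U_e\) avoids \(Z^1\), so \(e\) has colour \(1\). Its hook belongs to our family or conflicts with a member of it. A cycle through the family therefore passes within bounded distance of \(x\).
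\end{proof}

\section{Cycles in graphs of slow growth}\label{sec:slow}

\begin{proposition}[Slow growth]\label{prop:slow}
There is an absolute constant \(R_*\) such that for every \(L\) there is \(K\) with the following property. If \(X\) has a doubling radius \(R\ge R_*\) with \(b(R)\le L\), then \(X\) is \(K\)-good.
\end{proposition}

We use the main theorem of~\cite{DM} in the following form.

\begin{theorem}[DeVos and Mohar~\cite{DM}]\label{thm:DM}
Let \(U\subseteq V(X)\) satisfy \(0<|U|\le n/2\), and suppose that \(U\cup\partial U\) induces a connected graph. Put \(k=|\partial U|\), and suppose that \(X\) has diameter at least \(31(k+1)^2\). If \(|U|>2k^3+k^2\), then there are positive integers \(s,t\) with \(st\le k/2\), and a cyclically ordered partition of \(V(X)\) into blocks of size \(s\), such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item automorphisms permute the blocks and map consecutive blocks to consecutive blocks;
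\item adjacent vertices lie in blocks at most \(t\) apart;
\item \(U\) lies in a union \(Q\) of consecutive blocks with \(|Q\setminus U|\le k^3/2+k^2\).
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
By Lemma~\ref{lem:net}, there is an absolute integer constant \(C\) with \(b(1001R)\le Cb(R)\). Put
\[
 \kappa_1=(5^CC)^2+1,\qquad \kappa_2=11\kappa_1^5+1,\qquad \kappa_3=1000C\kappa_2^2,
\]
and let \(R_*\) be large in terms of these numbers. We may assume that \(n\) is large in terms of \(L\). Then \(R\) and the degree are at most \(L\), and the diameter is large.

We find \(K'=K'(L)\) such that every set \(F\) of edges at pairwise distance at least \(K'\) lies on a cycle passing within distance \(K'\) of every vertex. Since the degree is at most \(L\), any matching splits into a number of such sets bounded in terms of \(L\), so this suffices. Choose an end \(u_e\) of each \(e\in F\), called its \emph{base}.

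\smallskip
\noindent\emph{Case 1: some nonempty set \(U\) in a ball of radius \(100R\) has \(k:=|\partial U|\le\kappa_3\) and \(|U|>10k^5\).}

We have \(|U|\le L^{100}\). The graph induced by \(U\cup\partial U\) has at most \(k\) components, so one of them has the form \(U'\cup\partial U'\) with \(U'\subseteq U\), \(|U'|>10k^4\) and \(|\partial U'|\le k\). Apply Theorem~\ref{thm:DM} to \(U'\). The set \(Q\) has at least \(20k^3\) blocks, of which at most \(2k^3\) are not contained in \(U'\). Thus \(U'\) contains three consecutive blocks. Put \(q=L^{100}+\kappa_3\). By transitivity, any two vertices in equal or consecutive blocks are at distance at most \(q\). Adjacent vertices lie in blocks at most \(q\) apart.

Take \(K'=100q^3\), and enlarge \(F\) to be maximal subject to its bases being at least \(100q^2\) blocks apart. As \(n\) is large, \(|F|\ge3\). Midway between each two consecutive bases, take \(q\) consecutive blocks, and add paths of length at most \(q\) to make their union connected. Call the resulting set a \emph{plug}. It extends at most \(q^2\) blocks beyond the chosen ones, so the plugs are disjoint and far from \(F\).

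For \(e\in F\), let \(W_e\) consist of the vertices outside the plugs that lie between the chosen blocks on either side of \(e\). Then \(\partial W_e\) lies in the two neighbouring plugs. Contract each of these plugs to a vertex. No vertex of \(W_e\) separates the ends of \(e\) from the plugs, as \(X\) is 2-connected. Neither plug separates \(e\) from the other, as we can walk from block to block by paths of length at most \(q\). By Menger's theorem, the two plugs are joined by a path through \(e\) with interior in \(W_e\). Joining consecutive paths within the plugs gives a cycle through \(F\). By maximality, every vertex is within distance \(K'\) of a base.

\smallskip
\noindent\emph{Case 2: there is no such set \(U\).}

We first prove a local connectivity statement.

\smallskip
\noindent\textbf{Claim.} \emph{Let \(1\le t\le42\) and \(1\le k\le\kappa_2\). Any two subsets of \(B(x,tR)\), each with more than \(11k^5\) vertices, are joined by \(k\) disjoint paths in \(B^*=B(x,(2t+4)R)\).}

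\smallskip
Let \(S\) be any set of fewer than \(k\) vertices. Geodesics between vertices of \(B'=B(x,(t+2)R)\) lie in \(B^*\). By Lemma~\ref{lem:traffic}, at most \(k(88R+1)b(88R)\) ordered pairs in \(B'\) are not connected in \(B^*\setminus S\). By averaging, some vertex is connected in \(B^*\setminus S\) to all but at most \(100CkR\) vertices of \(B'\). Let \(G\) be the set of all vertices connected to it in \(B^*\setminus S\).

Put \(\rho=\lfloor R/(3k)\rfloor\). In Case~2, every ball with radius between \(10\kappa_3^5\) and \(R\) has more than \(\kappa_3\) boundary vertices. Hence
\[
 b(\rho)\ge\kappa_3(\rho-10\kappa_3^5)>100CkR.
\]
Suppose that \(y\in B(x,tR)\) is joined in \(X-S\) to a vertex at distance \(R\) from \(y\), and take such a path within \(B(y,R)\). Its vertices attain \(R+1>k(2\rho+1)\) different distances from \(y\). One of them, say \(z\), is therefore at distance greater than \(\rho\) from \(S\). The ball \(B(z,\rho)\subseteq B'\) avoids \(S\) and meets \(G\), so \(y\in G\).

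For all other \(y\in B(x,tR)\setminus S\), the components of \(X-S\) containing them lie in \(B(x,(t+1)R)\). Their union has boundary in \(S\), so it has at most \(10k^5\) vertices. Thus both given sets meet \(G\), and \(S\) does not separate them. Menger's theorem proves the claim.

\smallskip
\emph{Initial cycles.}
Take \(K'=21L\), and enlarge \(F\) to be maximal subject to its bases being more than \(20R\) apart. Every vertex is then within distance \(20R\) of a base. Call two edges of \(F\) \emph{neighbours} if their bases are within distance \(41R\). This defines a connected graph on \(F\).

For \(e\in F\), 2-connectivity gives disjoint paths from the two ends of \(e\), each with \(11\kappa_2^5+1\) vertices. By the claim with \(t=1\), they are joined by \(\kappa_2\) disjoint paths, which we may take to meet them only at their ends. The one that starts furthest along the first path gives a cycle through \(e\), of length at least \(\kappa_2\), in \(B(u_e,6R)\). These cycles are disjoint.

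\smallskip
\emph{Merging.}
We maintain disjoint cycles covering \(F\), each containing an edge of \(F\). The vertices of each cycle are partitioned into subpaths, called \emph{fragments}, which contain no edge of \(F\) and have diameter at most \(176R\). Initially each cycle minus its edge of \(F\) is one fragment. Any ball of radius \(1000R\) contains at most \(C\) bases. Thus initially at most \(C\) fragments meet any ball of radius \(88R\). Also, \(F\) splits into \(C\) classes, within each of which the bases are more than \(1000R\) apart.

We process the classes in turn, and show that each multiplies the bound on the number of fragments meeting a ball of radius \(88R\) by at most five. For each \(e\) in the current class, repeat the following step while some neighbour of \(e\) lies on a different cycle.

Every current cycle is either an initial cycle or contains two bases, so it has length at least \(\kappa_2\). The cycles through \(e\) and its neighbour therefore each have \(\kappa_2\) vertices in \(B(u_e,42R)\). The claim gives \(\kappa_1\) disjoint paths between them in \(B(u_e,88R)\). Each contains a subpath from the cycle through \(e\) to another cycle, with interior avoiding all the cycles. At most \(5^CC\) fragments meet this ball, so two of these subpaths join the same pair of fragments. In each of the two fragments, delete the edges and internal vertices between the two points of attachment. Adding the two subpaths merges the two cycles and retains all edges of \(F\). Each of the two fragments splits in two, and the nonempty interiors of the added paths become fragments.

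This step adds at most four fragments and reduces the number of cycles meeting \(B(u_e,88R)\). If the bound was \(f\) at the start of the class, the step is performed at most \(f\) times for \(e\). All affected fragments lie in \(B(u_e,264R)\), so any ball of radius \(88R\) is affected by at most one member of the class. The bound thus rises to at most \(5f\), as required.

At the end, any two neighbours lie on the same cycle, so one cycle contains \(F\). It passes within distance \(20R\le K'\) of every vertex.
\end{proof}

\section{Proof of the main theorem}\label{sec:assembly}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a sufficiently large \(N_*\), so that Proposition~\ref{prop:fast} applies and \(N_*^{\alpha/8}\ge R_*\). Let \(L\ge N_*\) be an integer supplied by that proposition. We show that \(X\) is \(K_0\)-good for an absolute constant \(K_0\). We may assume \(n\ge L\).

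Let \(N\) be the least integer with \(N\ge N_*\) and \(r(N)>N^{\alpha/4}\). Then \(N\le n+1\). If \(N=n+1\), Proposition~\ref{prop:fast} applies with \(R=r(n)\).

Suppose \(N\le n\). All balls of radius at most \(N^{\alpha/4}\) have fewer than \(N\) vertices. Put \(R_0=\lceil2N^{\alpha/8}\rceil\). There are at least \((\alpha/10)\log_{10}N\) radii of the form \(R=10^iR_0\), with \(i\ge0\), for which \(10R\le N^{\alpha/4}\). The product of the corresponding ratios \(b(10R)/b(R)\) is less than \(N\). Hence one of them is at most \(10^{10/\alpha}=A\). Fix this doubling radius \(R\), and note that \(R\ge R_*\) and \(b(R)<N\).

If \(N\le L^2\), Proposition~\ref{prop:slow} applies with \(L^2\) in place of \(L\). Otherwise \(N_*\le\lceil\sqrt N\rceil<N\), and minimality of \(N\) gives \(r(\lceil\sqrt N\rceil)\le R_0\). Consequently
\[
 L\le\sqrt N\le b(R)<N,\qquad R\le N^{\alpha/4}\le b(R)^{\alpha/2}.
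\]
Minimality of \(N\) also gives the remaining hypothesis of Proposition~\ref{prop:fast}. Thus \(X\) is \(K_0\)-good in every case.

Take \(K=2K_0\). Parts (iii) and (iv) hold by the definition of goodness. For (i), cover a matching that misses at most one vertex by \(K_0\) cycles, and add a cycle through the missing vertex if there is one. For (ii), Vizing's theorem splits the edges of a graph of maximum degree \(\Delta\ge1\) into at most \(\Delta+1\le2\Delta\) matchings, each of which is covered by \(K_0\) cycles.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.
\bibitem{Babai} L. Babai, Long cycles in vertex-transitive graphs, \emph{J. Graph Theory} 3 (1979), 301--304.
\bibitem{BS} L. Babai and M. Szegedy, Local expansion of symmetrical graphs, \emph{Combin. Probab. Comput.} 1 (1992), 1--11.
\bibitem{BF} J. Beck and T. Fiala, ``Integer-making'' theorems, \emph{Discrete Appl. Math.} 3 (1981), 1--8.
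\bibitem{BDMP} B. Bedert, N. Dragani\'c, A. M\"uyesser and M. Pavez-Sign\'e, The Lov\'asz conjecture holds for moderately dense Cayley graphs, arXiv:2603.08675.
\bibitem{BCPS} M. Buci\'c, M. Christoph, A. Pokrovskiy and R. Steiner, Towards the Lov\'asz conjecture via sublinear expanders, arXiv:2606.09742.
\bibitem{BCPS2} M. Buci\'c, M. Christoph, A. Pokrovskiy and R. Steiner, Lov\'asz conjecture holds asymptotically, working draft, 2026.
\bibitem{CHM} D. Christofides, J. Hladk\'y and A. M\'ath\'e, Hamilton cycles in dense vertex-transitive graphs, \emph{J. Combin. Theory Ser. B} 109 (2014), 34--72.
\bibitem{DeVos} M. DeVos, Longer cycles in vertex transitive graphs, arXiv:2302.04255.
\bibitem{DM} M. DeVos and B. Mohar, Small separations in vertex transitive graphs, arXiv:1110.4885.
\bibitem{DMMPS} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy and B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.
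\bibitem{GR} C. Godsil and G. Royle, \emph{Algebraic Graph Theory}, Springer, 2001.
\bibitem{GLSTY} C. Groenland, S. Longbrake, R. Steiner, J. Turcotte and L. Yepremyan, Longest cycles in vertex-transitive and highly connected graphs, \emph{Bull. Lond. Math. Soc.} 57 (2025), no.~10.
\bibitem{LM} B. Li and A. Methuku, A nearly linear bound for the Lov\'asz conjecture, arXiv:2609.38135.
\bibitem{Lovasz} L. Lov\'asz, Problem 11, in \emph{Combinatorial Structures and their Applications} (Calgary, 1969), Gordon and Breach, 1970.
\bibitem{MZ} J. Ma and Z. Zhao, Linear circumference in vertex-transitive graphs, arXiv:2610.02053.
\bibitem{NSTW} S. Norin, R. Steiner, S. Thomass\'e and P. Wollan, Small hitting sets for longest paths and cycles, preprint, 2025.
\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006), 229--251.
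\end{thebibliography}

\end{document}
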